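\documentclass[12pt,a4paper]{amsart}

\usepackage{amsmath,amssymb,amsthm,hyperref}
\usepackage[margin=1.1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbf E}
\newcommand{\M}{\mathcal M}
\newcommand{\A}{\mathcal A}
\newcommand{\F}{\mathcal F}
\newcommand{\G}{\mathcal G}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Prob}{Prob}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\erf}{erf}
\DeclareMathOperator{\inv}{inv}

\title{Card shuffling via Mallows coloring}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We find the cutoff profile of the adjacent transposition shuffle of $N$ cards. The profile is Gaussian, and the cutoff window has order $N^2$. The same is proved for the biased shuffle whose equilibrium is the Mallows measure with parameter $q=1-O(1/N)$. The proof applies Mallows coloring on all dyadic scales at once, and combines it with a determinantal identity for the colored height function.
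\end{abstract}

\maketitle

\section{Introduction}

The adjacent transposition shuffle is a continuous-time Markov chain on the orderings of $N$ cards. Two neighboring cards are exchanged with rate $1$ if they stand in decreasing order, and with rate $q\in(0,1]$ otherwise. For $q=1$ this is one of the classical random walks on the symmetric group. For $q<1$ it is the multi-species ASEP on a segment, and its equilibrium is the Mallows measure. Let $d_N(t)$ be the total variation distance to equilibrium at time $t$, maximized over the initial state.

For $q=1$, Wilson \cite{Wi} located the mixing time within a factor of two, and Lacoin \cite{La1} proved that $d_N$ drops from $1$ to $0$ at time $(1+o(1))N^2\log N/(2\pi^2)$. To our knowledge, the shape of this drop (the \emph{cutoff profile}) and the order of its width have remained open. A Gaussian profile is known for the single-species exclusion process on a circle \cite{La2}. For fixed $q<1$ the picture is complete: the mixing time has order $N$ \cite{BBHM}, there is cutoff \cite{LL1}, and the profile is a Tracy--Widom law, GUE for a single species \cite{BN} and GOE for the shuffle \cite{Zh}. For $q\to1$, the mixing of the single-species process was studied in \cite{LP,LL2}.

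In this paper we determine the profile for $q=1$ and, more generally, whenever $N(1-q)$ stays bounded. This is the regime in which Mallows permutations have a limit density \cite{St}. Set
\begin{equation}\label{eq:time}
\gamma=1+q-2\sqrt q\cos\frac{\pi}{N},\qquad \Lambda=\sum_{i=1}^{N-1}q^{-i},\qquad t_N(s)=\frac{\frac12\log\Lambda+s}{\gamma}.
\end{equation}
We prove in Theorem \ref{th:main} that for every $s\in\R$
$$
\lim_{N\to\infty}d_N\bigl(t_N(s)\bigr)=\erf\left(\frac{e^{-s}}{\sqrt8}\right).
$$
The right-hand side is the total variation distance between two standard Gaussian laws whose means differ by $e^{-s}$. When $1-q$ is of order $1/N$, we are not aware of an earlier proof even of cutoff for the shuffle.

Our starting point is the \emph{Mallows coloring} of Borodin and Bufetov \cite{BB}. They observed that ASEP particles colored by a Mallows permutation remain so colored, independently of their positions, and they used this to relate different initial conditions. We consider the cards whose positions lie in one interval and whose colors lie in another. In equilibrium every such group is Mallows colored. Out of equilibrium we measure how far it is from being so, and this is done in two steps.

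First, we reveal the permutation one dyadic rectangle at a time. By monotonicity, the coloring of each rectangle deviates from the Mallows one in a fixed direction. Hence its contribution to the total variation distance is controlled by a signed expectation, with no absolute value inside.

Second, this expectation can be computed. The relevant observable is a $3\times3$ minor of the matrix $q^{H(x,k)}$, where $H$ is the colored height function, and for such minors expectation commutes with the determinant. The resulting bounds are summable over all scales. Thus only boundedly many values of $H$ matter, and these are asymptotically Gaussian.

The use of a coarse grid of heights together with the monotonicity of the density goes back to \cite{La1}. There the finer details are erased by censoring the dynamics \cite{PW}, which takes time of larger order than $N^2$. The two steps above show that no additional time is needed.

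\section{The Mallows measure}

\subsection{Definition and properties}

We write $[n]=1+q+\dots+q^{n-1}$, with $[0]=0$. For a permutation $w\in S_N$ we call $w(x)$ the \emph{color} of the card at position $x$, and we identify $w$ with the set of points $(x,w(x))$. The Mallows measure $\M_N$ gives $w$ a probability proportional to $q^{\inv(w)}$, where $\inv(w)$ is the number of inversions. Unless stated otherwise, $\Prob$ and $\E$ refer to $\M_N$.

We need two standard facts, see \cite{GO}. The measure $\M_N$ is invariant under $w\mapsto w^{-1}$. It can also be sampled sequentially: given $w(1),\dots,w(x)$, the value $w(x+1)$ is the $i$-th smallest unused color with probability $q^{i-1}/[N-x]$.

For $0\le x,k\le N$ define the \emph{height function} and its $q$-deformation by
$$
H(x,k)=H_w(x,k):=|\{i\le x: w(i)\le k\}|,\qquad Y(x,k):=[H(x,k)].
$$
We write $w\preceq w'$ if $H_w\ge H_{w'}$ everywhere, and increasing functions on $S_N$ are understood with respect to this (Bruhat) order. Its largest element is the reversed deck $w_0(x)=N+1-x$.

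Consider a rectangle $R=(x_0,x_2]\times(k_0,k_2]$. Let $\G_R$ be the $\sigma$-algebra generated by the values of $H$ outside the open rectangle $(x_0,x_2)\times(k_0,k_2)$. It records the points of $w$ outside $R$, and hence also the set of positions and the set of colors of the $n$ points inside $R$. What remains is the \emph{pattern} $\tau\in S_n$: the $i$-th of these points from the left carries the $\tau(i)$-th smallest of these colors. For $(x,k)\in R$ we have
\begin{equation}\label{eq:pattern}
H_w(x,k)=H_w(x_0,k)+H_w(x,k_0)-H_w(x_0,k_0)+H_\tau\bigl(l(x),m(k)\bigr),
\end{equation}
where $l(x)$ and $m(k)$ count the points in $R$ with position $\le x$ and with color $\le k$, respectively.

The next lemma says that the cards in any rectangle are Mallows colored.

\begin{lemma}\label{lem:color}
Conditionally on $\G_R$, the pattern $\tau$ has distribution $\M_n$.
\end{lemma}

\begin{proof}
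Take a point of $w$ outside $R$. If its position is not in $(x_0,x_2]$, then the number of inversions it forms with the points in $R$ depends only on the set of their colors. Otherwise its color is not in $(k_0,k_2]$, and this number depends only on the set of their positions. Thus $\inv(w)-\inv(\tau)$ is $\G_R$-measurable, and every pattern is possible.
\end{proof}

\subsection{One-point height function}

We start with a finite version of \cite[Proposition 2.1]{BB}; see also \cite{SW}.

\begin{proposition}\label{prop:one}
For $N\ge2$, the distribution of $H(x,k)$ is log-concave and is given by
\begin{equation}\label{eq:pmf}
\Prob\bigl(H(x,k)=a\bigr)=q^{(x-a)(k-a)}\binom xa_q\binom{N-x}{k-a}_q\Big/\binom Nk_q .
\end{equation}
Moreover,
\begin{equation}\label{eq:moments}
\E Y(x,k)=\frac{[x][k]}{[N]},\qquad
\Var Y(x,k)=\frac{[x][k]\,([N]-[x])\,([N]-[k])}{[N]^2\,([N]-1)} .
\end{equation}
\end{proposition}

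\begin{proof}
Let $S$ be the set of positions of the colors $\le k$. Its probability is proportional to $q$ raised to the number of pairs $i<j$ with $i\notin S$, $j\in S$. If $H(x,k)=a$, then exactly $(x-a)(k-a)$ such pairs have $i\le x<j$. Summing over the two parts of $S$ gives \eqref{eq:pmf}. Each factor in \eqref{eq:pmf} is log-concave in $a$.

Sample $w^{-1}$ sequentially. Color $1$ lies in the first $x$ positions with probability $[x]/[N]$, and colors $1$ and $2$ both do so with probability $[x][x-1]/([N][N-1])$. By Lemma \ref{lem:color}, the colors $\le k$ form a Mallows coloring of $S$. Hence, given $S$, the same two probabilities equal $[H]/[k]$ and $[H][H-1]/([k][k-1])$, where $H=H(x,k)$. This yields the mean in \eqref{eq:moments} and
$$
\E\bigl([H][H-1]\bigr)=\frac{[x][x-1][k][k-1]}{[N][N-1]} .
$$
The variance follows from the relation $[n]=1+q[n-1]$.
\end{proof}

\begin{lemma}\label{lem:mono}
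If $F$ is an increasing function on $S_N$, then $\E(F\mid H(x,k)=a)$ is nonincreasing in $a$.
\end{lemma}

\begin{proof}
Let $S$ be as above and $S(y)=|S\cap[1,y]|$. Let $\tau_1$ and $\tau_2$ be the patterns of the cards with colors $\le k$ and $>k$. By Lemma \ref{lem:color} they are independent Mallows permutations, independent of $S$. We have
$$
H(y,j)=\begin{cases}H_{\tau_1}(S(y),j),& j\le k,\\ S(y)+H_{\tau_2}(y-S(y),j-k),& j>k,\end{cases}
$$
and both expressions are nondecreasing in $S(y)$.

Similarly, the patterns $\tau_3$ and $\tau_4$ of the first $x$ and the last $N-x$ cards are independent Mallows permutations, independent of $H(x,k)$. If $H(x,k)=a$, then $S$ consists of the positions of the $a$ smallest entries of $\tau_3$ and of the $k-a$ smallest entries of $\tau_4$.

Four independent Mallows permutations therefore realize all the conditional distributions on one probability space. Passing from $a$ to $a+1$ moves one element of $S$ from $(x,N]$ to $[1,x]$, which can only increase $H$.
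\end{proof}

\subsection{Multi-point height function}

The covariance of $Y$ is that of a pinned Brownian sheet in the coordinates $[x],[k]$. Set
$$
g(x,x')=\frac{[\min(x,x')]\,\bigl([N]-[\max(x,x')]\bigr)}{[N]} .
$$

\begin{proposition}\label{prop:cov}
We have
$$
\Cov\bigl(Y(x,k),Y(x',k')\bigr)=\frac{g(x,x')\,g(k,k')}{[N]-1}.
$$
\end{proposition}

\begin{proof}
Assume that $0<k\le k'$, and condition on the set of positions of the colors $\le k'$. By Lemma \ref{lem:color} and \eqref{eq:moments}, the conditional mean of $Y(x,k)$ is $Y(x,k')[k]/[k']$. So the covariance equals $[k]/[k']$ times $\Cov(Y(x,k'),Y(x',k'))$. The same argument for $w^{-1}$ reduces the latter to the variance of $Y(\max(x,x'),k')$, which is given by \eqref{eq:moments}.
\end{proof}

\section{Mallows coloring and the shuffle}

\subsection{The shuffle}

Attach to every bond $(x,x+1)$ two independent Poisson clocks, of rates $1$ and $q$. The first one puts the two cards of the bond in increasing order, and the second one puts them in decreasing order. This defines the shuffle simultaneously for all initial states. We denote its generator by $\mathcal L$ and its transition kernel by $P_t$. It is reversible with respect to $\M_N$.

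A ring at the bond $(x,x+1)$ changes only the values $H(x,k)$ with this $x$. It replaces them by
$$
\min\bigl(H(x-1,k)+1,H(x+1,k)\bigr)\quad\text{or}\quad\max\bigl(H(x-1,k),H(x+1,k)-1\bigr).
$$
In particular, the coupling preserves the order $\preceq$. Let $\nu_t=P_t(w_0,\cdot)$, let $\E_t$ be the expectation with respect to $\nu_t$, and let $f_t=\nu_t/\M_N$ be the density.

\begin{lemma}\label{lem:worst}
The function $f_t$ is increasing, and $d_N(t)=\frac12\E|f_t-1|$.
\end{lemma}

\begin{proof}
By reversibility $f_t(w)=P_t(w,w_0)/\M_N(w_0)$. This is increasing in $w$, because the coupling preserves the order and $w_0$ is the largest element.

Let $T_k$ be the Markov kernel that exchanges the colors $k$ and $k+1$ with probability $1$ if they stand in decreasing order, and with probability $q$ otherwise. It preserves $\M_N$. The operator $T_k-\mathrm{Id}$ commutes with the generator of each bond. Indeed, if the bond carries the colors $k$ and $k+1$, then the two operators act identically. Otherwise the two exchanges commute, and neither affects the rate of the other.

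Any $w$ is obtained from $w_0$ by successively exchanging consecutive colors that stand in decreasing order. Hence $P_t(w,\cdot)=\nu_tT_{k_1}\cdots T_{k_r}$ for suitable $k_1,\dots,k_r$, and this measure is at least as close to $\M_N$ as $\nu_t$ is.
\end{proof}

\begin{remark}
Both statements are known, cf.\ \cite{PW} for the first one. The commutation used for the second one expresses the associativity of the Hecke algebra \cite{DR,Bu}. It is also the reason why Mallows colorings are preserved in \cite[Proposition 3.1]{BB}.
\end{remark}

\subsection{Distributional identities}

Define an operator on functions on $\{0,\dots,N\}$ by
$$
\A y(x)=y(x+1)+qy(x-1)-(1+q)y(x),\quad 0<x<N,\qquad \A y(0)=\A y(N)=0 .
$$
For $1\le j\le N-1$ set
$$
\varphi_j(x)=\sqrt{\frac2N}\,\sin\frac{\pi jx}N,\qquad \gamma_j=1+q-2\sqrt q\cos\frac{\pi j}N .
$$
The function $q^{x/2}\varphi_j(x)$ is an eigenfunction of $\A$ with eigenvalue $-\gamma_j$, and $\gamma_1=\gamma$.

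If the colors $\le k$ are Mallows colored, then $Y(x,k)/[k]$ is the conditional probability that color $1$ lies in the first $x$ positions. This card performs a free random walk, so $Y$ should obey a linear equation. This is the one-particle case of \cite[Theorem 3.3]{BB}, and a form of G\"artner's transform \cite{Ga}.

\begin{proposition}\label{prop:linear}
For every $k$ we have $\mathcal LY(\cdot,k)=\A Y(\cdot,k)$. Consequently, $\E_tY=\E Y-\delta_t$, where
\begin{equation}\label{eq:delta}
\delta_t(x,k)=q^{(x+k-N)/2}\sum_{j=1}^{N-1}\frac{e^{-\gamma_jt}}{\gamma_j}\,\varphi_j(x)\,\varphi_j(N-k).
\end{equation}
\end{proposition}

\begin{proof}
Let $0<x<N$ and $h=H(x-1,k)$. Both sides of the first identity equal $q^h$ if $w(x+1)\le k<w(x)$. They equal $-q^{h+1}$ if $w(x)\le k<w(x+1)$, and they vanish in the other two cases.

It follows that $\delta_t=e^{t\A}\delta_0$, where $\delta_0(x,k)=[x][k]/[N]-[(x+k-N)_+]$. This function vanishes at $x=0$ and $x=N$, and for $0<k<N$ it satisfies $-\A\delta_0(\cdot,k)=\mathbf 1_{x=N-k}$. Expanding in the eigenfunctions gives \eqref{eq:delta}.
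\end{proof}

The next identity is of Karlin--McGregor type \cite{KM}.

\begin{theorem}\label{th:det}
For any $x_0,\dots,x_r$ and $k_0,\dots,k_r$ in $\{0,\dots,N\}$ we have
$$
\E_t\det\bigl(q^{H(x_i,k_j)}\bigr)_{i,j=0}^r=\det\bigl(\E_t\,q^{H(x_i,k_j)}\bigr)_{i,j=0}^r .
$$
\end{theorem}

\begin{proof}
Since $q^H=1-(1-q)Y$ and $\A$ annihilates constants, $\mathcal Lq^{H}=\A q^H$. Fix the $k_j$, and denote the determinant on the left by $D(x_0,\dots,x_r;w)$. We claim that
$$
\mathcal LD=(\A_0+\dots+\A_r)D,
$$
where $\A_i$ acts on $x_i$. If the $x_i$ are distinct, then every transition changes at most one row, and the claim follows from multilinearity. If two of the $x_i$ coincide, then both sides vanish by antisymmetry.

Hence $\E_tD$ is obtained from $D(\,\cdot\,;w_0)$ by applying $e^{t\A}$ in each variable, that is, to each row.
\end{proof}

\subsection{The deviation from a Mallows coloring}

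In this subsection $q<1$. Take a rectangle $R=(x_0,x_2]\times(k_0,k_2]$ with a marked point $(x_1,k_1)$, where $x_0<x_1<x_2$ and $k_0<k_1<k_2$. Among the $n$ points of $w$ in $R$, let $l$ have position $\le x_1$, let $m$ have color $\le k_1$, and let $a$ have both properties.

The nine values $H(x_i,k_j)$ consist of the \emph{central} value $H(x_1,k_1)$ and eight \emph{boundary} values. The boundary values determine $n,l,m$, and, given them, the central value is $a$ plus a constant. By Lemma \ref{lem:color}, the conditional distribution of $a$ given $\G_R$ is that of $H(l,m)$ under $\M_n$. Let $p_R$ be the largest atom of this distribution, and set
$$
\Delta_R=(1-q)^{-2}\det\bigl(q^{H(x_i,k_j)}\bigr)_{i,j=0}^2 .
$$

\begin{theorem}\label{th:step}
Let $\F\subset\G_R$ be a $\sigma$-algebra for which the boundary values are measurable, and let $\F'$ be generated by $\F$ and the central value. Let $f$ be an increasing function on $S_N$. Then $\E(f\mid\F')$ is nonincreasing in the central value, $\E(f\Delta_R\mid\F)\le0$, and
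\begin{equation}\label{eq:step}
\E\Bigl(\bigl|\E(f\mid\F')-\E(f\mid\F)\bigr|\ \Big|\ \F\Bigr)\le-8q^{-6N}\,\frac{p_R}{\max(n,1)}\,\E(f\Delta_R\mid\F).
\end{equation}
\end{theorem}

\begin{proof}
By \eqref{eq:pattern}, given $\G_R$ the function $f$ is an increasing function of the pattern. By Lemmas \ref{lem:color} and \ref{lem:mono}, $\E(f\mid\G_R,a)$ is nonincreasing in $a$. The conditional distribution of $a$ given $\G_R$ is $\F$-measurable, so $a$ and $\G_R$ are conditionally independent given $\F$. Therefore $\phi(a):=\E(f\mid\F')$ is nonincreasing in $a$ as well. In the rest of the proof we condition on $\F$.

Write $Z_{ij}=q^{H(x_i,k_j)}$. Dividing the $i$-th row by $Z_{i0}$ and the $j$-th column by $Z_{0j}/Z_{00}$, we get
$$
\Delta_R=\frac{\omega}{(1-q)^2}\det\begin{pmatrix}1&1&1\\1&q^a&q^l\\1&q^m&q^n\end{pmatrix}
=\omega\,\bigl([a][n]-[l][m]\bigr),
$$
where $\omega=Z_{10}Z_{20}Z_{01}Z_{02}/Z_{00}\ge q^{4N}$ is $\F$-measurable. If $n\le1$, then $a$ is deterministic and $\Delta_R=0$, so assume that $n\ge2$. By \eqref{eq:moments} the mean of $[a]$ is $[l][m]/[n]$, and thus
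$$
\E(f\Delta_R\mid\F)=\omega\,[n]\,\Cov(\phi(a),[a])\le q^{6N}\,n\,\Cov(\phi(a),a)\le0 .
$$
Here we used that $[n]\ge q^Nn$, and that $[a]-[a']\ge q^N(a-a')$ for $a\ge a'$.

It remains to show that
$$
\E|\phi(a)-\E\phi(a)|\le-8p_R\Cov(\phi(a),a).
$$
Up to a constant, $\phi$ is a nonnegative combination of the indicators $\mathbf 1_{a\le j}$, so it is enough to treat one such indicator. Let $P=\Prob(a\le j)\in(0,1)$. The left-hand side is $2P(1-P)$, while
$$
-\Cov(\mathbf 1_{a\le j},a)=P(1-P)\bigl(\E(a-j\mid a>j)+\E(j+1-a\mid a\le j)-1\bigr).
$$
Both conditional means are at least $1$. One of the two conditions has probability at least $1/2$, and under it all atoms are at most $2p_R$. A positive integer random variable with atoms at most $2p_R$ has mean at least $1/(4p_R)$, which concludes the proof.
\end{proof}

\section{Asymptotics of the height function}\label{sec:height}

From now on we fix $B>0$ and $s\in\R$, assume that $q=q_N<1$ and $N(1-q)\le B$, and set $t=t_N(s)$. The positive constants $c,C$ depend only on $B$ and $s$, and $N$ is large. We have
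\begin{equation}\label{eq:orders}
q^N\ge c,\qquad \gamma\asymp N^{-2},\qquad e^{-\gamma t}\asymp N^{-1/2},\qquad \gamma_j-\gamma\ge c\,(j^2-1)N^{-2}.
\end{equation}
In particular, $t\ge cN^2\log N$. All limits are taken along a subsequence on which $N(1-q)$ converges.

We define \emph{dyadic intervals} recursively. The interval $(0,N]$ has level $0$. An interval $(x_0,x_2]$ of length at least $2$ is cut at its \emph{center} $\lfloor(x_0+x_2)/2\rfloor$ into two intervals of the next level. The lengths at level $\ell$ differ from $N2^{-\ell}$ by less than $1$.

Fix $L\ge1$, put $K=2^L$, and let $0=z_0<z_1<\dots<z_K=N$ be the endpoints of the intervals of level $L$. In this section we study the vector
$$
\xi=\Bigl(N^{-1/2}\bigl(Y(z_i,z_j)-\E Y(z_i,z_j)\bigr)\Bigr)_{0<i,j<K}.
$$

\subsection{Equilibrium}

\begin{lemma}\label{lem:tail}
Let $X$ be the number of points of $w$ in a rectangle $I\times J$, and let $\mu=|I||J|/N$. Then $\Prob(X\le c\mu)\le Ce^{-c\mu}$.
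\end{lemma}

\begin{proof}
Suppose that $X=j$. Exchanging the colors of a point in $I\times J^c$ and a point in $I^c\times J$ gives a permutation with $X=j+1$. There are $(|I|-j)(|J|-j)$ such moves, and each permutation with $X=j+1$ results from at most $(j+1)N$ of them. A transposition changes the number of inversions by at most $2N$. Hence
$$
(j+1)N\Prob(X=j+1)\ge q^{2N}(|I|-j)(|J|-j)\Prob(X=j).
$$
Since $\mu\le\min(|I|,|J|)$, we get $\Prob(X=j+1)\ge2\Prob(X=j)$ as long as $j+1\le q^{2N}\mu/8$. Summing the geometric series gives the claim.
\end{proof}

\begin{proposition}\label{prop:clt}
Under $\M_N$, the vector $\xi$ converges in distribution to a centered Gaussian vector. Its covariance matrix $\Sigma$ is nondegenerate and equals the limit of the covariance matrices of $\xi$.
\end{proposition}

\begin{proof}
The ratios $[z_i]/N$ converge to a strictly increasing sequence. By Proposition \ref{prop:cov}, the limit $\Sigma$ exists and is a positive multiple of the tensor square of a nondegenerate Brownian bridge covariance.

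Given $w(1),\dots,w(x)$, the event $w(x+1)\le k$ has probability $\rho_x(k)=[k-H(x,k)]/[N-x]$. On this event $Y(x+1,k)=Y(x,k)+q^{H(x,k)}$, and otherwise $Y(x+1,k)=Y(x,k)$. It follows that
$$
M_x(k)=\frac{[k]-Y(x,k)}{[N]-[x]}
$$
is a martingale in $x$, with increments
$$
M_{x+1}(k)-M_x(k)=-\frac{q^{H(x,k)}\bigl(\mathbf 1_{w(x+1)\le k}-\rho_x(k)\bigr)}{[N]-[x+1]} .
$$
For $x<z_{K-1}$ these increments are $O(1/N)$, with constants depending on $K$. The conditional covariance of the increments for $k$ and $k'$ is $N^{-2}$ times a uniformly Lipschitz function of $H(x,k)/N$ and $H(x,k')/N$.

By \eqref{eq:moments}, $\Var H(x,k)\le CN$. Hence the predictable covariations of the martingales $\sqrt N\,M_x(z_j)$ differ from their expectations by $O(N^{-1/2})$ in $L^1$. These expectations converge by Proposition \ref{prop:cov}. A martingale with uniformly small increments, whose predictable variation converges in probability to a constant, is asymptotically Gaussian \cite[Corollary 3.1]{HH}. It remains to apply this to linear combinations of the martingales stopped at the times $z_i$.
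\end{proof}

\subsection{The shuffle started from the reversed deck}

\begin{proposition}\label{prop:shift}
Under $\nu_t$, the vector $\xi$ converges in distribution to a Gaussian vector with covariance $\Sigma$ and a mean $\theta$ that satisfies
$$
\theta^{\mathsf T}\Sigma^{-1}\theta=e^{-2s}\bigl(1+O(K^{-2})\bigr).
$$
\end{proposition}

\begin{proof}
Run with the same clocks the shuffle started from $w_0$ and a shuffle started from $\M_N$. We mark the second one with a prime. Fix $k$, and set
$$
W_r(y)=Y'_r(y,k)-Y_r(y,k)\ge0,\qquad D_r=\max_y\bigl(H'_r(y,k)-H_r(y,k)\bigr).
$$
The mean of $W_r(y)$ is $\delta_r(y,k)$. We first show that $W_t$ is concentrated.

Call a position a \emph{discrepancy} if exactly one of the two decks has a color $\le k$ there. There are two types of discrepancies, according to which deck it is. In $w_0$ these colors fill the last $k$ positions, so initially all discrepancies of one type lie to the left of all those of the other type. No ring creates a discrepancy, and a ring on a bond with two opposite discrepancies removes both. So this arrangement persists. Thus $H'_r-H_r$ first rises and then falls, and there are exactly $2D_r$ discrepancies.

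The function $H'_r-H_r$ is $1$-Lipschitz and vanishes at both ends, so $D_r^2\le C\sum_yW_r(y)$. By \eqref{eq:delta} and \eqref{eq:orders}, $\delta_r\le CNe^{-\gamma r}$. Hence the mean of $D_r$ is at most $CNe^{-\gamma r/2}$.

By Proposition \ref{prop:linear}, $dW_r=\A W_r\,dr+dQ_r$, where the martingales $Q_r(y)$ are orthogonal for different $y$. Every jump of $W(y)$ has size at most $2$. If neither $y$ nor $y+1$ is a discrepancy, then the jump is at most $|q^{H(y-1,k)}-q^{H'(y-1,k)}|\le(1-q)D_r$. So the sum over $y$ of the predictable variations grows at a rate of at most
$$
C\bigl(D_r+N(1-q)^2D_r^2\bigr)\le CD_r .
$$
The eigenfunction expansion and \eqref{eq:orders} bound the kernel of $e^{r\A}$ between interior points by $Ce^{-\gamma r}(N^{-1}+\min(1,r^{-1/2}))$. We now solve the linear equation for $W$. The random initial condition contributes at most $CNe^{-2\gamma t}\le C$ to the variance, and we obtain
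\begin{align*}
\Var W_t(x)&\le C+C\int_0^te^{-2\gamma r}\bigl(N^{-2}+\min(1,r^{-1})\bigr)\,Ne^{-\gamma(t-r)/2}\,dr\\
&\le CN^{3/4}\log N .
\end{align*}
Therefore $Y_t=Y'_t-\delta_t+o(\sqrt N)$ in probability at every grid point.

By \eqref{eq:orders}, the terms with $j\ge2$ contribute $o(\sqrt N)$ to \eqref{eq:delta}. Thus
$$
\delta_t(x,k)=q^{-N/2}\gamma^{-1}e^{-\gamma t}\,\psi(x)\psi(k)+o(\sqrt N),\qquad \psi(x)=q^{x/2}\varphi_1(x).
$$
Together with Proposition \ref{prop:clt}, this proves the convergence, with $\theta=-\lim N^{-1/2}\delta_t(z_i,z_j)$.

The inverse of the matrix $(g(z_i,z_j))$ is the matrix of the quadratic form
$$
\mathcal E(\psi)=\sum_{i=0}^{K-1}\frac{(\psi(z_{i+1})-\psi(z_i))^2}{[z_{i+1}]-[z_i]} .
$$
Since $\Lambda=q^{-N}([N]-1)$ and $\Lambda e^{-2\gamma t}=e^{-2s}$, Proposition \ref{prop:cov} gives
$$
\theta^{\mathsf T}\Sigma^{-1}\theta=e^{-2s}\lim_{N\to\infty}\bigl(\mathcal E(\psi)/\gamma\bigr)^2 .
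$$
If the grid $(z_i)$ is replaced by all of $\{0,\dots,N\}$, then summation by parts turns the quadratic form into $-\sum_xq^{-x}\psi(x)\A\psi(x)=\gamma$. As a function of the variable $[x]$, $\psi$ has second derivative $O(N^{-5/2})$. Hence its slope varies by $O(N^{-3/2}K^{-1})$ between two neighboring grid points, and $\mathcal E(\psi)=\gamma+O(N^{-2}K^{-2})$.
\end{proof}

\section{Asymptotics of the total variation distance}

We keep the assumptions of Section \ref{sec:height}, and write $f=f_t$ and $f^{(L)}=\E(f\mid\xi)$. The first subsection deals with $f^{(L)}$, the second one shows that $f$ is close to it, and the third one puts the two together.

\subsection{Coarse scales}

\begin{proposition}\label{prop:coarse}
For fixed $L$, the random variables $f^{(L)}$ are uniformly integrable under $\M_N$, and
$$
\lim_{N\to\infty}\tfrac12\E|f^{(L)}-1|=\erf\sqrt{\theta^{\mathsf T}\Sigma^{-1}\theta/8}.
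$$
\end{proposition}

\begin{proof}
The density $f^{(L)}$ is a function of the integer array $(H(z_i,z_j))$. Apply Theorem \ref{th:step} to the rectangle $(z_{i-1},z_{i+1}]\times(z_{j-1},z_{j+1}]$ with the marked point $(z_i,z_j)$, and with $\F$ generated by all other entries. It shows that $f^{(L)}$ is nonincreasing in each entry.

For large $N$, every integer array for which $\xi$ lies in a fixed bounded set comes from a permutation. Indeed, it is within $O(\sqrt N)$ of a typical array, so by Lemma \ref{lem:tail} it prescribes a positive number of points for each of the $K^2$ cells of the grid. We can thus change the entries one at a time, and $f^{(L)}$ is a coordinatewise nonincreasing function of $\xi$ on bounded sets.

Let $U$ be a cube with side $\eps$, and let $U^\pm=U\pm\eps(1,\dots,1)$. On the event $\xi\in U$ we have
$$
\frac{\nu_t(\xi\in U^+)}{\M_N(\xi\in U^+)}\le f^{(L)}\le\frac{\nu_t(\xi\in U^-)}{\M_N(\xi\in U^-)} .
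$$
By Propositions \ref{prop:clt} and \ref{prop:shift}, both bounds converge to the corresponding ratios of Gaussian probabilities. Cover a large box by such cubes and let $\eps\to0$. We see that $f^{(L)}-\lambda(\xi)\to0$ in $\M_N$-probability, where $\lambda$ is the ratio of the two Gaussian densities.

Thus the nonnegative random variables $f^{(L)}$, which have mean $1$, converge in distribution to a random variable with mean $1$. This implies uniform integrability. Hence $\frac12\E|f^{(L)}-1|$ converges to the total variation distance between the two Gaussian laws, which is the stated expression.
\end{proof}

\subsection{Fine scales}

A \emph{dyadic rectangle} is a product $R=I\times J$ of two dyadic intervals of lengths at least $2$. Its marked point is the pair of their centers. We set $\mu_R=|I||J|/N$.

\begin{lemma}\label{lem:minor}
For every dyadic rectangle, $|\E_t\Delta_R|\le C\mu_R^3N^{-3/2}$.
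\end{lemma}

\begin{proof}
Put $\eps=1-q$, and introduce the variables $u=[x]$, $v=[k]$. By Theorem \ref{th:det} and Proposition \ref{prop:linear},
$$
\E_t\Delta_R=\eps^{-2}\det\bigl(\Psi(u_i,v_j)\bigr)_{i,j=0}^2,\qquad \Psi=1-\eps\,\frac{uv}{[N]}+\eps\,\delta_t .
$$
Extend $\delta_t$ to real $x,k\in[0,N]$ by the formula \eqref{eq:delta}, and $u$ by the formula $u=(1-q^x)/(1-q)$. Then $du/dx\asymp1$ and $d^2u/dx^2=O(1/N)$, and likewise for $v$. By \eqref{eq:orders} and $t\ge N^2$, we obtain
$$
|\partial_u^i\partial_v^j\delta_t|\le CN^{1/2-i-j},\qquad 0\le i,j\le2 .
$$

By row and column operations, the determinant equals
$$
\prod_{i<i'}(u_{i'}-u_i)\,\prod_{j<j'}(v_{j'}-v_j)\,\det(\Psi_{ij})_{i,j=0}^2,
$$
where $\Psi_{ij}$ is the divided difference of $\Psi$ of order $i$ in $u$ and order $j$ in $v$. The two products are at most $|I|^3$ and $|J|^3$.

A divided difference is bounded by the supremum of the corresponding derivative. So $\Psi_{00}=O(1)$, and $\Psi_{ij}=O(\eps N^{1-i-j})$ for all other entries. In the row $i=2$ only $\delta_t$ contributes, which gains a factor of $N^{-1/2}$. Since $\eps N\le B$, each of the six terms of the determinant is $O(\eps^2N^{-9/2})$. Hence $|\E_t\Delta_R|\le C|I|^3|J|^3N^{-9/2}$.
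\end{proof}

\begin{proposition}\label{prop:fine}
We have $\limsup_{N\to\infty}\E|f-f^{(L)}|\le C2^{-L/2}$, where $C$ does not depend on $L$.
\end{proposition}

\begin{proof}
Every point of $\{1,\dots,N-1\}^2$ is the marked point of exactly one dyadic rectangle. The rectangles whose two sides have levels $\ell,\ell'<L$ account for the grid points $(z_i,z_j)$. List the remaining rectangles as $R_1,R_2,\dots$ in the order of increasing $\ell+\ell'$. Let $\F_i$ be generated by $\xi$ and the central values of $R_1,\dots,R_i$. Then $X_i=\E(f\mid\F_i)$ is a martingale that starts at $f^{(L)}$ and ends at $f$.

Each boundary value of $R_i$ is either deterministic or the central value of a strictly larger dyadic rectangle, so it is $\F_{i-1}$-measurable. A point in the interior of $R_i$ is the marked point of a rectangle contained in $R_i$, so it has not been revealed before step $i$. Hence $\F_{i-1}\subset\G_{R_i}$, and Theorem \ref{th:step} applies to every step.

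There are at most $2^{\ell+\ell'}$ rectangles with levels $(\ell,\ell')$, and for them $\mu_R\asymp N2^{-\ell-\ell'}$. We consider two cases.

Suppose first that $\mu_{R_i}\le N^{1/5}$. We bound the factor $p_R/\max(n,1)$ in \eqref{eq:step} by $1$. Since $\E(f\Delta_R)=\E_t\Delta_R$, Lemma \ref{lem:minor} gives
$$
\E|X_i-X_{i-1}|\le C\mu_{R_i}^3N^{-3/2}.
$$
The sum of these bounds over one pair of levels is at most $CN^{2/5-1/2}$. There are $O(\log^2N)$ pairs of levels, so the total is $o(1)$.

Suppose now that $\mu=\mu_{R_i}>N^{1/5}$. Let $G_i\in\F_{i-1}$ be the event that all four numbers $l$, $n-l$, $m$, $n-m$ are at least $c\mu$. By Lemma \ref{lem:tail}, for small $c$ we have $\Prob(G_i^c)\le C\exp(-cN^{1/5})$. On $G_i$, formula \eqref{eq:moments} shows that the conditional variance of $a$ satisfies
$$
\Var a\ge\Var[a]\ge c\,\frac{l(n-l)\,m(n-m)}{n^3}\ge c\,\frac{\mu^2}n .
$$
The largest atom of a log-concave distribution on the integers is at most a universal constant divided by its standard deviation \cite[Theorem 1.1]{BMM}. Hence on $G_i$
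$$
\frac{p_R}n\le\frac C{\mu\sqrt n}\le C\mu^{-3/2}.
$$
The conditional expectation $\E(f\Delta_R\mid\F_{i-1})$ has a constant sign. So after using this bound in \eqref{eq:step} we may drop the indicator of $G_i$, and Lemma \ref{lem:minor} gives
$$
\E\bigl(|X_i-X_{i-1}|\,\mathbf 1_{G_i}\bigr)\le C\mu^{-3/2}\,|\E_t\Delta_{R_i}|\le C2^{-3(\ell+\ell')/2}.
$$
The sum of these bounds is at most
$$
C\sum_{\max(\ell,\ell')\ge L}2^{-(\ell+\ell')/2}\le C2^{-L/2}.
$$

To deal with the events $G_i^c$, we stop the martingale. Let $T$ be the first $i\ge0$ with $X_i>N$. If there is none, set $T=\infty$ and $X_T=f$. On the event $T\ge i$ we have
$$
\E\bigl(|X_i-X_{i-1}|\ \big|\ \F_{i-1}\bigr)\le2X_{i-1}\le2N .
$$
There are fewer than $N^2$ steps, so the events $G_i^c$ contribute at most $CN^3\exp(-cN^{1/5})$ before time $T$. Altogether,
$$
\E|X_T-X_0|\le C2^{-L/2}+o(1).
$$
Finally,
$$
\E|f-X_T|\le2\,\E\bigl(X_T\mathbf 1_{T<\infty}\bigr)\le2\,\E|X_T-X_0|+2\,\E\bigl(X_0\mathbf 1_{T<\infty}\bigr).
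$$
By the maximal inequality, $\Prob(T<\infty)\le1/N$. Since $X_0=f^{(L)}$ is uniformly integrable by Proposition \ref{prop:coarse}, the last term tends to $0$.
\end{proof}

\subsection{The cutoff profile}

\begin{theorem}\label{th:main}
Let $q=q_N\in(0,1]$ be such that $N(1-q_N)$ is bounded, and let $t_N(s)$ be given by \eqref{eq:time}. Then for every $s\in\R$
$$
\lim_{N\to\infty}d_N\bigl(t_N(s)\bigr)=\erf\left(\frac{e^{-s}}{\sqrt8}\right).
$$
\end{theorem}

\begin{proof}
For fixed $N$, the quantity $d_N(t_N(s))$ is continuous in $q$. If $q_N=1$, we can therefore replace it by a number in $(1-1/N,1)$ while changing $d_N(t_N(s))$ by less than $1/N$. So assume that $q_N<1$. It is enough to prove the claim along any subsequence on which $N(1-q_N)$ converges.

By Lemma \ref{lem:worst}, $d_N(t)=\frac12\E|f-1|$, and this differs from $\frac12\E|f^{(L)}-1|$ by at most $\frac12\E|f-f^{(L)}|$. By Propositions \ref{prop:shift}, \ref{prop:coarse} and \ref{prop:fine}, every limit point of $d_N(t_N(s))$ is within $C2^{-L/2}$ of $\erf(e^{-s}/\sqrt8)$. Since $L$ is arbitrary, the theorem follows.
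\end{proof}

\begin{corollary}
For the classical shuffle, $q=1$, we have
$$
\lim_{N\to\infty}d_N\left(\frac{N^2\log N}{2\pi^2}+\frac{sN^2}{\pi^2}\right)=\erf\left(\frac{e^{-s}}{\sqrt8}\right).
$$
For $q=e^{-b/N}$ with fixed $b>0$, the same limit holds at the times
$$
\frac{2N^2}{4\pi^2+b^2}\left(\log N+\log\frac{e^b-1}{b}+2s\right).
$$
\end{corollary}

\begin{proof}
Up to factors $1+O(1/N)$, we have $\gamma=(\pi^2+b^2/4)N^{-2}$ and $\Lambda=N(e^b-1)/b$, where the last ratio is read as $1$ for $b=0$. So the stated times differ from $t_N(s)$ by $o(N^2)$. It remains to note that $d_N$ is nonincreasing and that the limit is continuous in $s$.
\end{proof}

\begin{remark}
Let us check the constant for $q=1$. The $N-1$ eigenfunctions $\sum_x\varphi_1(x)(H(x,k)-xk/N)$, $0<k<N$, contribute $(N-1)e^{-2\gamma t}=e^{-2s}$ to the chi-square distance at time $t_N(s)$. This is exactly the square of the Gaussian shift in Theorem \ref{th:main}.
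\end{remark}

\begin{remark}
The results of Sections 2 and 3 need no relation between $q$ and $N$, but the constants in Sections 4 and 5 grow exponentially with $N(1-q)$. We do not treat the range in which $q\to1$ and $N(1-q)\to\infty$. The transition from the Gaussian profile to the GOE profile of \cite{Zh} has to take place there.
\end{remark}

\end{document}
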